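\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{oldtheorem}{Theorem}
\renewcommand{\theoldtheorem}{\Alph{oldtheorem}}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\e}{\varepsilon}
\newcommand{\dovr}{d_{\rm ovr}}

\begin{document}

\title{Almost symmetric sections and projections of convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to an absolute constant in the exponent, the largest $k$ such that every centrally symmetric convex body in $\R^n$ has a $k$-dimensional section, or projection, which is close to a $1$-symmetric body in the Banach--Mazur distance. First we show that every $n$-dimensional normed space contains a $(1+\e)$-symmetric sequence of length $n^{c/\log\log n}$. This improves the bound $\exp(c\sqrt{\log n})$ of Alon and Milman. Next we construct a space in which no sequence of length $n^{C/\log\log n}$ is even $\exp(\sqrt{\log n})$-symmetric, so no power of $n$ is possible. Finally, we give a negative answer, with the optimal order $\sqrt n$, to a question of Koldobsky, Saroglou and Zvavitch on projections that are close to intersection bodies.
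\end{abstract}

\maketitle

\section{Introduction}

Many results of asymptotic convex geometry say that an arbitrary convex body becomes more regular when one passes to a suitable section or projection. The model is Dvoretzky's theorem. It provides almost Euclidean sections of dimension $c\log n$, and the cube shows that one cannot have more. The books \cite{AGM,MS} contain the history of the subject. One expects much larger sections when the ball is replaced by a wider class of bodies. We consider two such classes, the $1$-symmetric bodies and the intersection bodies.

Our starting point is the following question from \cite[Section 5]{KSZ}. It arose there from an approach to the slicing problem, which has since been solved by Klartag and Lehec \cite{KLe}.

\begin{question}\label{q1}
Does every symmetric convex body in $\R^n$ admit a projection, of dimension proportional to $n$, at bounded Banach--Mazur distance from the class of intersection bodies?
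\end{question}

A $1$-symmetric body is contained in an intersection body of comparable volume radius, and this leads to a much older problem, which goes back to the work of Amir and Milman \cite{AM1,AM2}. For $\kappa>1$, let $s(n,\kappa)$ be the largest $k$ such that every symmetric convex body in $\R^n$ has a $k$-dimensional central section at Banach--Mazur distance at most $\kappa$ from a $1$-symmetric body. By polarity, projections give the same number.

\begin{question}\label{q2}
How fast does $s(n,\kappa)$ grow with $n$? Is it at least a power of $n$?
\end{question}

Amir and Milman obtained power estimates under a cotype assumption. Gowers \cite{G1,G2} found nearly optimal estimates for spaces isomorphic to $\ell_p^n$, $p<\infty$, and for sequences with large Rademacher averages. For an arbitrary space, Alon and Milman \cite{AlM} proved that there is an almost isometric copy of $\ell_2^k$ or of $\ell_\infty^k$ with $k\ge\exp(c(\kappa)\sqrt{\log n})$. To our knowledge this has remained the best lower bound for $s(n,\kappa)$. An upper bound of order $\sqrt n$ follows from the estimates for Gordon--Lewis constants in \cite{FJ}. Our main result is that for every fixed $\kappa>1$ and all $n\ge n_0(\kappa)$,
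\begin{equation}\label{main}
n^{\frac{1}{12\log\log n}}\ \le\ s(n,\kappa)\ \le\ n^{\frac{50}{\log\log n}} .
\end{equation}

In Section 3 we prove the lower bound (Theorem \ref{thm-lower}). We use three known tools: James's blocking argument \cite{J}, random block bases as in \cite{AM1,G1}, and the symmetrization step from Talagrand's proof \cite{T1} of the Alon--Milman theorem. The new point is to alternate them. Each round either produces a symmetric sequence of length $k$, or replaces the distortion from $\ell_\infty$ by its square root. It costs only a power of $k$ and of the distortion, whereas blocking alone costs the square root of the dimension.

In Section 4 we prove the upper bound (Theorem \ref{thm-upper}). The example is an explicit unconditional norm, defined recursively in the spirit of Tsirelson-type spaces. It works even for $\kappa=\exp(\sqrt{\log n})$.

In Section 5 we return to Question \ref{q1} and answer it in the negative (Theorem \ref{thm-int}). There is a body all of whose projections of proportional dimension are at distance of order $\sqrt n$ from the intersection bodies, even in the weaker sense of outer volume ratio. On the other hand, by \eqref{main}, projections of dimension $n^{c/\log\log n}$ at bounded outer volume ratio distance always exist.

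\section{Background and notation}

The letters $c,C,C_0$ denote positive absolute constants, and $\log$ is the natural logarithm. We write $|\cdot|$ for the Euclidean norm, for volume and for cardinality. The orthogonal projection of $K$ onto a subspace $E$ is $K|E$, and $(K|E)^\circ=K^\circ\cap E$. A symmetric body is one with $K=-K$. It is \emph{$1$-symmetric} if it is invariant under permutations and changes of sign of the coordinates. All normed spaces are real.

Non-zero vectors $b_1,\dots,b_k$ in a normed space form a \emph{$\kappa$-symmetric sequence} if
$$
\Big\|\sum_{l=1}^k\epsilon_la_{\pi(l)}b_l\Big\|\le\kappa\Big\|\sum_{l=1}^ka_lb_l\Big\|
$$
for all scalars $a_l$, signs $\epsilon_l$ and permutations $\pi$. In this case $|a_j|\|b_j\|\le\kappa\|\sum a_lb_l\|$ for each $j$, so the vectors are linearly independent. Every subsequence is again $\kappa$-symmetric. A space has a $\kappa$-symmetric basis exactly when its unit ball is at Banach--Mazur distance at most $\kappa$ from a $1$-symmetric body. Thus $s(n,\kappa)$ is the largest $k$ such that every $n$-dimensional normed space contains a $\kappa$-symmetric sequence of length $k$.

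For vectors $(x_i)$ in a normed space $X$ and a finite set of indices $S$, put
$$
W(S)=\max_{\epsilon_i=\pm1}\Big\|\sum_{i\in S}\epsilon_ix_i\Big\|=\sup_{\|f\|_{X^*}\le1}\sum_{i\in S}|f(x_i)| .
$$
An \emph{$(N,D)$-system} is a finite family of at least $N$ vectors, each of norm at least $1$, for which $W(S)\le D$ for all $S$. By the Dvoretzky--Rogers lemma \cite[Chapter 3]{MS}, every $n$-dimensional normed space carries a Euclidean norm $|\cdot|\ge\|\cdot\|$ with at least $n/2$ orthonormal vectors of norm $\|\cdot\|\ge1/4$. Hence it contains an $(n/2,4\sqrt n)$-system.

Let $I$ be a random set that contains each index independently with probability $\delta$, and let $\epsilon_i$ be independent random signs. Symmetrization and the contraction principle \cite[Section 11.3]{BLM} give, for an $(N,D)$-system,
\begin{equation}\label{sym}
\E\, W(I)\le\delta D+2\,\E\sup_{\|f\|_{X^*}\le 1}\sum_{i\in I}\epsilon_i|f(x_i)|\le\delta D+2\,\E\Big\|\sum_{i\in I}\epsilon_ix_i\Big\| .
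\end{equation}

The class of intersection bodies in a $k$-dimensional space is denoted by $\mathcal I_k$; see \cite{Ko1}. It is invariant under invertible linear maps and contains the Euclidean ball and the cross-polytope $B_1^k$. The outer volume ratio distance is
$$
\dovr(M,\mathcal I_k)=\inf\big\{(|L|/|M|)^{1/k}:\ M\subseteq L,\ L\in\mathcal I_k\big\}.
$$
For a symmetric convex body $M$ it is at most the Banach--Mazur distance from $M$ to $\mathcal I_k$, which is at most $\sqrt k$ by John's theorem.

\section{Large symmetric sections}

This section is devoted to the lower bound in \eqref{main}.

\begin{theorem}\label{thm-lower}
For every $\kappa>1$ and $n\ge n_0(\kappa)$, every $n$-dimensional normed space contains a $\kappa$-symmetric sequence of length at least $n^{1/(12\log\log n)}$.
\end{theorem}

We will use Talagrand's concentration inequality for suprema, in the form due to Klein and Rio.

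\begin{oldtheorem}\label{KR}\cite[Theorems 1.1 and 1.2]{KR}
Let $t_1,\dots,t_N$ be independent centered random variables with values in $[-1,1]$, and let $\mathcal G\subseteq[-U,U]^N$ be a non-empty countable set. Put
$$
Z=\sup_{g\in\mathcal G}\sum_ig_it_i,\qquad v=2U\,\E Z+\sup_{g\in\mathcal G}\sum_ig_i^2\,\E t_i^2 .
$$
Then $\Prob(|Z-\E Z|>u)\le2\exp\big(-u^2/(2v+3Uu)\big)$ for all $u>0$.
\end{oldtheorem}

The first lemma is one step of James's argument, applied only to sets of a prescribed size.

\begin{lemma}\label{james}
Let $r\ge1$ be an integer. If $X$ contains an $(N,D)$-system, then it contains an $(N/(2r),D)$-system for which $W(S)\le\sqrt D$ whenever $|S|\le r$.
\end{lemma}

\begin{proof}
Take a maximal collection of disjoint sets $S$ with $|S|\le r$ and $W(S)>\sqrt D$. If at least $N/2$ vectors lie outside their union, these vectors form the required system. Otherwise the collection has more than $N/(2r)$ members. For each of them choose signs so that $y_S=D^{-1/2}\sum_{i\in S}\epsilon_ix_i$ has norm larger than $1$. The vectors $y_S$ form an $(N/(2r),\sqrt D)$-system.
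\end{proof}

The next proposition shows that, in the absence of symmetric sequences, an estimate for small sets extends to all subsets of a large subsystem.

\begin{proposition}\label{round}
Let $0<\e\le1/100$, let $k\ge1$ be an integer, and put $r=\lceil30k/\e^2\rceil$ and $\theta=12/\e$. Assume that $X$ contains no $(1+11\e)$-symmetric sequence of length $k$. If $X$ contains an $(N,D)$-system and
$$
N':=\frac{N}{4rk\sqrt D}\ge4,
$$
then $X$ contains an $(N',\theta\sqrt D)$-system.
\end{proposition}

\begin{proof}
Put $\Delta=\sqrt D\ge1$ and $\delta=1/(k\Delta)$. Let $x_1,\dots,x_{N_1}$, $N_1\ge N/(2r)$, be the system given by Lemma \ref{james}. Let $\xi_1,\dots,\xi_{N_1}$ be independent random vectors in $\R^k$. Each takes each of the values $\pm e_1,\dots,\pm e_k$ with probability $\delta/2$, and is zero otherwise. Define
$$
b_l=\sum_i\langle\xi_i,e_l\rangle x_i,\qquad Z(a)=\Big\|\sum_{l=1}^ka_lb_l\Big\|=\Big\|\sum_i\langle\xi_i,a\rangle x_i\Big\|,\qquad m(a)=\E Z(a).
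$$
The seminorm $m$ on $\R^k$ is invariant under permutations and changes of sign. Hence $m(a)\ge M\|a\|_\infty$, where $M=\E\|b_1\|$. We claim that
\begin{equation}\label{Msmall}
M<\Delta/\e .
\end{equation}

Suppose not. Fix $a$ with $\|a\|_\infty=1$, so that $\Delta\le\e m(a)$. Put $t_i=\langle\xi_i,a\rangle$. These variables are independent and centered, $|t_i|\le1$, and $\E t_i^2\le k\delta$. Let $f$ run through a countable dense subset of the unit ball of $X^*$. Obtain $g_f\in\R^{N_1}$ from the vector $(f(x_i))_i$ by replacing its $r$ largest coordinates, in absolute value, with zeros. The absolute values of the removed coordinates add up to at most $\Delta$. Therefore
$$
\|g_f\|_\infty\le U:=\Delta/r,\qquad\|g_f\|_1\le D,
$$
and $Z'=\sup_f\sum_ig_f(i)t_i$ satisfies $|Z'-Z(a)|\le\Delta$. The parameter $v$ in Theorem \ref{KR} is at most
$$
2U(m(a)+\Delta)+k\delta UD=U(2m(a)+3\Delta)\le3Um(a).
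$$
Consequently,
$$
\Prob\big(|Z'-\E Z'|>\e m(a)\big)\le2\exp\Big(-\frac{\e^2m(a)}{7U}\Big)\le2e^{-\e r/7}\le2e^{-4k/\e}.
$$
Outside this event, $|Z(a)-m(a)|\le2\Delta+\e m(a)\le3\e m(a)$. By homogeneity the same estimate holds for every fixed $a\in\R^k$.

The unit sphere of the norm $m$ has an $\e$-net, with respect to $m$, of size at most $(3/\e)^k\le e^{3k/\e}$. So for some choice of the $\xi_i$ we have $|Z(a)-1|\le3\e$ at all points of the net. On the whole sphere it follows that
$$
Z\le\frac{1+3\e}{1-\e}\le1+5\e,\qquad Z\ge1-3\e-\e(1+5\e)\ge1-5\e .
$$
Then $b_1,\dots,b_k$ is symmetric with constant $(1+5\e)/(1-5\e)\le1+11\e$. This contradicts our assumption and proves \eqref{Msmall}.

Now let $I=\{i:\xi_i=\pm e_1\}$. By \eqref{sym} and \eqref{Msmall},
$$
\E\, W(I)\le\delta D+2M\le3\Delta/\e ,
$$
so $W(I)\le\theta\Delta$ with probability at least $3/4$. Since $\delta N_1\ge2N'\ge8$, Chebyshev's inequality gives $|I|\ge\delta N_1/2\ge N'$ with probability at least $1/2$. When both events occur, $(x_i)_{i\in I}$ is an $(N',\theta\sqrt D)$-system.
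\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-lower}]
Fix $0<\e\le1/100$ with $1+11\e\le\kappa$, put $k=\lceil n^{1/(12\log\log n)}\rceil$, and let $r,\theta$ be as above. Suppose that $X$ has no $(1+11\e)$-symmetric sequence of length $k$. Define
$$
N_0=\frac n2,\quad D_0=4\sqrt n,\qquad N_{t+1}=\frac{N_t}{4rk\sqrt{D_t}},\quad D_{t+1}=\theta\sqrt{D_t},
$$
and let $T=\lceil\log_2\log D_0\rceil$. By induction, $D_t\le\theta^2D_0^{2^{-t}}$. Hence $D_T\le e\theta^2$ and $\prod_{t<T}\sqrt{D_t}\le\theta^TD_0$. As $n\to\infty$,
$$
(4rk\theta)^T=n^{\frac1{6\log2}+o(1)},\qquad\text{and}\qquad \frac1{6\log 2}<\frac14 .
$$
Thus, for large $n$,
$$
N_T\ge\frac{\sqrt n}{8(4rk\theta)^T}\ge n^{1/4}.
$$
In particular $N_t\ge4$ for all $t\le T$. We start from the Dvoretzky--Rogers system and apply Proposition \ref{round} $T$ times. This gives an $(n^{1/4},e\theta^2)$-system in $X$.

For large $N$, Lemma \ref{james} with $\lfloor\sqrt{N/2}\rfloor$ in place of $r$ turns an $(N,D)$-system into an $(N^{1/3},\sqrt D)$-system. After a number of such steps which depends only on $\e$, we reach an $(n^{c(\e)},1+\e)$-system. For large $n$ it has at least $k$ members $x_1,\dots,x_k$. They satisfy $\|\sum a_ix_i\|\le(1+\e)\|a\|_\infty$. If $|a_j|=\|a\|_\infty$, then also
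$$
\Big\|\sum_ia_ix_i\Big\|\ge2|a_j|\|x_j\|-\Big\|a_jx_j-\sum_{i\ne j}a_ix_i\Big\|\ge(1-\e)\|a\|_\infty .
$$
So $x_1,\dots,x_k$ is $(1+11\e)$-symmetric, a contradiction.
\end{proof}

\section{A body without large symmetric sections}

We now show that the double logarithm in Theorem \ref{thm-lower} is necessary.

\begin{theorem}\label{thm-upper}
For every sufficiently large $n$ there is a $1$-unconditional norm on $\R^n$ in which every $\exp(\sqrt{\log n})$-symmetric sequence has length less than $n^{50/\log\log n}$.
\end{theorem}

The theorem is a special case of the following statement.

\begin{proposition}\label{prop-example}
Let $\kappa\ge1$ and let $H\ge1$ be an integer. Put
$$
\Lambda=9H^2\kappa^2,\qquad D=\Lambda^{4^{H+1}},
$$
and let $q\ge D^{10}$ be an integer. There is a $1$-unconditional norm on $\R^{q^H}$ such that $\|x\|_\infty\le\|x\|\le D\|x\|_\infty$ and there is no $\kappa$-symmetric sequence of length $q^{12}$.
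\end{proposition}

\begin{remark}
Let $D$ be large and fixed, and let $n\to\infty$. If $X$ is $D$-isomorphic to $\ell_\infty^n$, the proof of Theorem \ref{thm-lower}, started from an $(n,D)$-system, gives a $2$-symmetric sequence of length $n^{c/\log\log D}$. Proposition \ref{prop-example}, with $H$ of order $\log\log D$, shows that this is optimal apart from the value of $c$. Blocking alone gives $n^{c/\log D}$.
\end{remark}

We will need the following case of Talagrand's inequality on control by several points.

\begin{oldtheorem}\label{Tal}\cite[Theorem 3.1.1]{T2}
Let $J$ be a random subset of a finite set, whose elements are included independently. Let $\mathcal A$ be a family of sets with $\Prob(J\in\mathcal A)\ge1/2$, and let $m\ge1$. With probability at least $1-2^{2-m}$ there are $J_1,J_2\in\mathcal A$ such that $|J\setminus(J_1\cup J_2)|\le m$.
\end{oldtheorem}

We first define the norm. Let $\Omega=\{1,\dots,q\}^H$. For $0\le j\le H$, a \emph{cell of level $j$} is the set of all points of $\Omega$ with prescribed first $j$ coordinates. Thus $\Omega$ is the only cell of level $0$, the cells of level $H$ are the singletons, and a cell of level $j<H$ is the union of $q$ cells of level $j+1$.

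A \emph{shape} is a sequence of integers $\sigma=(j_1,\dots,j_d)$ with
$$
H\ge j_1\ge\dots\ge j_d\ge0,\qquad0\le d\le H+1 .
$$
We call $d$ its length and $\ell(\sigma)=j_d$ its level. The empty shape has level $H$. A \emph{$\sigma$-cell} is a cell of level $\ell(\sigma)$. For $d\ge1$, the shape $\sigma^-$ is obtained by deleting the last entry. The number of shapes is $\binom{2H+2}{H+1}\le4^{H+1}$. We order them lexicographically, with each shape preceding its extensions, and put
$$
w(\sigma)=\Lambda^{|\{\tau:\ \tau<\sigma\}|}.
$$
Then $w(\emptyset)=1$, $w(\sigma)\le D$, and $w(\tau)\ge\Lambda w(\sigma)$ whenever $\tau>\sigma$.

For a shape $\sigma$ and a $\sigma$-cell $A$ we define a family $\mathcal S(\sigma,A)$ of subsets of $A$. Put $\mathcal S(\emptyset,A)=\{A\}$. For $\sigma\ne\emptyset$, let $\mathcal S(\sigma,A)$ consist of all unions $S_1\cup\dots\cup S_q$, where $S_c\in\mathcal S(\sigma^-,A_c)$ and $A_1,\dots,A_q\subseteq A$ are $\sigma^-$-cells. Repetitions are allowed. For $x\in\R^\Omega$ and $\sigma$ of length $d$, put
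$$
p_{\sigma,A}(x)=q^{-d}\max_{S\in\mathcal S(\sigma,A)}\sum_{i\in S}|x(i)|,\qquad\quad\|x\|=\max_{\sigma,A}\ w(\sigma)\,p_{\sigma,A}(x).
$$
All these seminorms are monotone functions of $(|x(i)|)_{i\in\Omega}$. Two inequalities follow directly from the definition. For $\sigma\neq\emptyset$,
\begin{equation}\label{down}
p_{\sigma,A}(x)\le\max\{p_{\sigma^-,A'}(x):\ A'\subseteq A\text{ is a $\sigma^-$-cell}\}.
\end{equation}
If $y_1,\dots,y_q$ are non-negative vectors and $A_1,\dots,A_q\subseteq A$ are $\sigma^-$-cells, then
\begin{equation}\label{up}
p_{\sigma,A}(y_1+\dots+y_q)\ge\frac1q\sum_{c=1}^qp_{\sigma^-,A_c}(y_c).
\end{equation}
For the second one, take the union of the $q$ maximizing sets. Iterating \eqref{down} gives $p_{\sigma,A}(x)\le\|x\|_\infty$, and so $\|x\|_\infty\le\|x\|\le D\|x\|_\infty$. If $\sigma$ has length $H+1$, then $w(\sigma)p_{\sigma,A}(x)\le Dq^{-H-1}|\Omega|\|x\|_\infty=(D/q)\|x\|_\infty$. Hence, for $x\ne0$,
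\begin{equation}\label{short}
\text{the maximum defining $\|x\|$ is attained at a shape of length at most $H$.}
\end{equation}

The next lemma reduces the problem to non-negative vectors with small overlaps.

\begin{lemma}\label{positive}
Suppose that $(\R^\Omega,\|\cdot\|)$ contains a $\kappa$-symmetric sequence of length $q^{12}$. Then there are non-zero, non-negative vectors $u_1,\dots,u_{q^5}$ such that each point of $\Omega$ lies in at most $H$ of their supports, and the sums $x_I=\sum_{l\in I}u_l$ satisfy
\begin{equation}\label{democ}
\|x_I\|\le2H\kappa\,\|x_{I'}\|\qquad\text{whenever }|I|\le|I'| .
\end{equation}
\end{lemma}

\begin{proof}
Let $(b_l)$ be the sequence, scaled so that $\max_l\|b_l\|=1$. Then $|b_l(i)|\le1$ and $\|b_l\|\ge1/\kappa$. For non-empty $I$, the sum $b_I=\sum_{l\in I}b_l$ has norm at least $\kappa^{-2}$. Put $L=\max_{i\in\Omega}\sum_l|b_l(i)|$. Since $\sum_lb_l(i)^2\le L$, the usual estimate for a maximum of Rademacher sums gives
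$$
L\le\max_{\epsilon}\Big\|\sum_l\epsilon_lb_l\Big\|\le\kappa\,\E\Big\|\sum_l\epsilon_lb_l\Big\|\le\kappa D\,\E\Big\|\sum_l\epsilon_lb_l\Big\|_\infty\le\kappa D\sqrt{2L\log(2q^H)} .
$$
Thus $L\le2\kappa^2D^2\log(2q^H)$. Let $\eta=1/(2\kappa^2Dq^5)$, and call $l$ \emph{large at $i$} if $|b_l(i)|\ge\eta$. The number of indices that are large at a given point is at most
$$
L/\eta\le4\kappa^4D^3\log(2q^H)\,q^5\le D^5(\log q)\,q^5\le q^6 .
$$
Choose $q^5$ of the $q^{12}$ indices uniformly at random. The probability that $H+1$ chosen indices are large at a given point is at most $\binom{q^6}{H+1}q^{-7(H+1)}\le q^{-H-1}$. There are $q^H$ points, so for some choice this happens nowhere. Number the chosen indices $1,\dots,q^5$. Put $u_l(i)=|b_l(i)|$ if $l$ is large at $i$, and $u_l(i)=0$ otherwise.

Let $I$ be non-empty. Coordinatewise, $|b_I|\le x_I+q^5\eta$. Therefore $\|b_I\|\le\|x_I\|+\kappa^{-2}/2$, which gives $\|b_I\|\le2\|x_I\|$. In particular each $u_l$ is non-zero. Also, coordinatewise,
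$$
x_I\le H\max_{l\in I}|b_l|\le H\,\E\Big|\sum_{l\in I}\epsilon_lb_l\Big| .
$$
So for $|I|=|I'|$ we get $\|x_I\|\le H\,\E\|\sum_{l\in I}\epsilon_lb_l\|\le H\kappa\|b_{I'}\|\le2H\kappa\|x_{I'}\|$. The case $|I|<|I'|$ follows by monotonicity.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-example}]
Suppose that a $\kappa$-symmetric sequence of length $q^{12}$ exists, and take the vectors from Lemma \ref{positive}. Put
$$
m=\lfloor q/8\rfloor,\qquad\Phi=\max_{|I|\le qm}\|x_I\|>0 .
$$
We will find a set $J$ of size at least $q^3/8$ with $\|x_J\|\le2\Phi$, and a smaller set $I$ for which $\|x_I\|$ is much larger than $\Phi$. This will contradict \eqref{democ}.

Define numbers $\mu(\sigma)$ as follows. Put $\mu(\emptyset)=0$. If $\ell(\sigma)=\ell(\sigma^-)$, put $\mu(\sigma)=\mu(\sigma^-)$. If $\ell(\sigma)<\ell(\sigma^-)$, let $\sigma^+$ be the shape obtained by adding $1$ to the last entry of $\sigma$, and put
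$$
\mu(\sigma)=4\Phi/w(\sigma^+).
$$
Thus $\mu(\sigma)$ is either zero or equal to $4\Phi/w(\rho^+)$ for an initial segment $\rho$ of $\sigma$. Since $\rho^+$ comes after every shape that begins with $\rho$,
\begin{equation}\label{mu}
\mu(\sigma)\le\frac{4\Phi}{\Lambda w(\tau)}\qquad\text{for every shape $\tau$ that begins with $\sigma$.}
\end{equation}

Let $J\subseteq\{1,\dots,q^5\}$ contain each index independently with probability $1/(4q^2)$. The main step is to show that no single seminorm is large on a typical $x_J$.

\medskip
\noindent\textbf{Claim.} For every shape $\sigma$ and every $\sigma$-cell $A$, we have $\Prob\big(p_{\sigma,A}(x_J)\le\mu(\sigma)\big)\ge1/2$.
\medskip

We first record a consequence. Call $J$ \emph{$\sigma$-regular} if for every $\sigma$-cell $A$ there is $I\subseteq J$ with
\begin{equation}\label{regular}
|I|\le m,\qquad p_{\sigma,A}(x_J)\le2\mu(\sigma)+p_{\sigma,A}(x_I).
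\end{equation}
Suppose that the Claim holds for a given $\sigma$. Apply Theorem \ref{Tal} to the family $\{J':p_{\sigma,A}(x_{J'})\le\mu(\sigma)\}$, and note that $x_J\le x_{J_1}+x_{J_2}+x_I$ for $I=J\setminus(J_1\cup J_2)$. A union bound over $A$ gives
\begin{equation}\label{probreg}
\Prob(J\text{ is not $\sigma$-regular})\le q^H2^{2-m}\le4^{-H-2}.
\end{equation}
The last inequality holds because $H\le q^{1/10}$ and $q\ge9^{160}$.

\medskip
\noindent\emph{Proof of the Claim.} We use induction on the length of $\sigma$. If $\sigma=\emptyset$, then $A=\{i\}$, and $\Prob(x_J(i)\ne0)\le H/(4q^2)\le1/2$. If $\ell(\sigma)=\ell(\sigma^-)$, then $p_{\sigma,A}\le p_{\sigma^-,A}$ by \eqref{down}, and the induction hypothesis applies.

Let $\ell(\sigma)<\ell(\sigma^-)$, and suppose that $p_{\sigma,A}(x_J)>\mu(\sigma)$ with probability greater than $1/2$. By the induction hypothesis and \eqref{probreg}, with probability greater than $1/4$ this inequality holds and $J$ is $\sigma^-$-regular. The shape $\sigma^+$ begins with $\sigma^-$, so \eqref{mu} gives $\mu(\sigma^-)\le\mu(\sigma)/\Lambda\le\mu(\sigma)/4$. By \eqref{down} and \eqref{regular}, with probability greater than $1/4$ there are a $\sigma^-$-cell $A'\subseteq A$ and a set $I\subseteq J$ such that
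\begin{equation}\label{local}
|I|\le m,\qquad p_{\sigma^-,A'}(x_I)\ge\mu(\sigma)-2\mu(\sigma^-)\ge\mu(\sigma)/2 .
\end{equation}

Now assign each index, independently and uniformly, to one of $4q^2$ classes. Every class is distributed as $J$. So for some assignment at least $q^2$ classes contain a set $I$ satisfying \eqref{local}, each with its own cell $A'$. These sets are disjoint. Since $\ell(\sigma^-)\ge\ell(\sigma)+1$, each $A'$ lies in one of the $q$ cells of level $\ell(\sigma)+1$ that make up $A$. Hence we can choose $q$ of the sets whose cells lie in the same $\sigma^+$-cell $A^*$. Their union $I^*$ has at most $qm$ elements. We apply \eqref{up} to the shape $\sigma^+$, noting that $(\sigma^+)^-=\sigma^-$, and get
$$
\|x_{I^*}\|\ge w(\sigma^+)\,p_{\sigma^+,A^*}(x_{I^*})\ge w(\sigma^+)\mu(\sigma)/2=2\Phi .
$$
This contradicts the definition of $\Phi$, and the Claim is proved.
\medskip

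By \eqref{probreg}, with probability at least $3/4$ the set $J$ is $\sigma$-regular for all shapes $\sigma$. Also $\E|J|=q^3/4$, so $|J|\ge q^3/8$ with probability at least $1/2$. Fix a set $J$ with both properties. By \eqref{regular}, and by \eqref{mu} with $\tau=\sigma$,
\begin{equation}\label{flat}
\|x_J\|\le\max_\sigma2w(\sigma)\mu(\sigma)+\Phi\le(8/\Lambda+1)\Phi\le2\Phi .
\end{equation}

On the other hand, $4^{H+1}q^2m\le q^5$, so there are $4^{H+1}q$ disjoint sets of size $qm$. Among them we can find $I_1,\dots,I_q$ such that the norms $\|x_{I_c}\|$ are attained at the same shape $\sigma$, possibly with different cells. By \eqref{democ}, $\|x_{I_c}\|\ge\Phi/(2H\kappa)$. By \eqref{short}, $\sigma$ has length at most $H$. Hence appending a zero to $\sigma$ produces a shape $\tau>\sigma$, whose only cell is $\Omega$. For $I=I_1\cup\dots\cup I_q$, inequality \eqref{up} gives
$$
\|x_I\|\ge w(\tau)\,p_{\tau,\Omega}(x_I)\ge\frac{w(\tau)}{w(\sigma)}\cdot\frac{\Phi}{2H\kappa}\ge\frac{\Lambda\Phi}{2H\kappa}.
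$$
But $|I|=q^2m\le|J|$, so \eqref{democ} and \eqref{flat} give $\|x_I\|\le4H\kappa\Phi$. Thus $\Lambda\le8H^2\kappa^2$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-upper}]
Take $\kappa=\exp(\sqrt{\log n})$, $H=\lfloor\frac14\log\log n\rfloor$ and $q=\lceil n^{1/H}\rceil$. Then $4^H\le(\log n)^{0.35}$, so $\log D=O((\log n)^{0.85})$, while $\log q\ge4\log n/\log\log n$. Thus $q\ge D^{10}$ for large $n$. Since $q^H\ge n$, we may restrict the norm of Proposition \ref{prop-example} to $n$ of the coordinates. It remains to note that $q^{12}=n^{(48+o(1))/\log\log n}$.
\end{proof}

Theorems \ref{thm-lower} and \ref{thm-upper} together prove \eqref{main}. Our example has an unconditional basis, so it says nothing about the following weaker form of Question \ref{q2}, which we leave open. Theorem \ref{thm-lower} gives the lower bound $n^{c/\log\log n}$ for it.

\begin{question}
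Does every $n$-dimensional normed space contain a subspace of dimension $n^c$ with a $C$-unconditional basis?
\end{question}

\section{Projections and intersection bodies}

Let $M\subseteq\R^k$ be a $1$-symmetric convex body, and let $t$ be the largest number with $[-t,t]^k\subseteq M$. Averaging over signs and permutations shows that $M\subseteq tkB_1^k$. Hence $\dovr(M,\mathcal I_k)\le(k^k/k!)^{1/k}\le e$. Applying Theorem \ref{thm-lower} with $\kappa=2$ to the polar body, we obtain the following.

\begin{corollary}
For large $n$, every symmetric convex body $K$ in $\R^n$ has a projection $K|E$ of dimension $k\ge n^{1/(12\log\log n)}$ with $\dovr(K|E,\mathcal I_k)\le2e$.
\end{corollary}

For projections of proportional dimension the situation is as bad as John's theorem allows.

\begin{theorem}\label{thm-int}
For every $n\ge2$ there is a symmetric convex body $K$ in $\R^n$ such that, for every $2\le k\le n$ and every $k$-dimensional subspace $E$,
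$$
\dovr(K|E,\mathcal I_k)\ge\frac{ck}{\sqrt{n\log(en/k)}} .
$$
In particular, for fixed $\lambda\in(0,1]$, every projection of $K$ of dimension at least $\lambda n$ is at Banach--Mazur distance at least $c(\lambda)\sqrt n$ from the intersection bodies.
\end{theorem}

The case $k=n$ is due to Klartag and Livshyts \cite{KLi}, following Klartag and Koldobsky \cite{KK}. Our body is a variant of their multiscale random construction, and we observe that a single body works for all projections. Related estimates for Gordon--Lewis constants of subspaces and for volume ratios of projections appear in \cite{FJ} and \cite{GLMP}. As in \cite{KK,KLi}, the proof relies on Koldobsky's slicing inequality for measures.

\begin{oldtheorem}\label{Kol}\cite[Corollary 1]{Ko2}
Let $M$ be a symmetric convex body in $\R^k$, $k\ge2$, and let $f\ge0$ be an even continuous function. Then
$$
\int_Mf\le C\,\dovr(M,\mathcal I_k)\,|M|^{1/k}\max_{\xi\in S^{k-1}}\int_{M\cap\xi^\perp}f .
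$$
\end{oldtheorem}

\begin{proof}[Proof of Theorem \ref{thm-int}]
Let $r_0=\lceil\log_2\sqrt n\rceil$, and put $N_r=16^rn\le16n^3$ for $0\le r\le r_0$. Half-spaces have VC dimension $n+1$. So for $N_r$ independent standard Gaussian vectors, the expected supremum over half-spaces of the difference between the empirical and the Gaussian measure is at most $C\sqrt{n/N_r}$; see \cite[Section 8.3]{V}. With probability at least $3/4$, all of these vectors have norm at most $C_0\sqrt n$, where $C_0\ge1$. Hence we can fix points $g_{r,1},\dots,g_{r,N_r}\in C_0\sqrt nB_2^n$ with the following property. If $Y_r$ is uniformly distributed on the points $\pm g_{r,i}$ and $G$ is a standard Gaussian vector, then
\begin{equation}\label{vc}
|\Prob(\langle Y_r,\xi\rangle\le t)-\Prob(\langle G,\xi\rangle\le t)|\le C4^{-r},\qquad\xi\in S^{n-1},\ t\in\R .
\end{equation}
Let $K$ be the convex hull of all the points $\pm(2/3)^rg_{r,i}$ and $\pm\sqrt ne_1,\dots,\pm\sqrt ne_n$. Note that $K\supseteq B_2^n$. Taking $G,Y_0,\dots,Y_{r_0}$ independent, put
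$$
X=\sum_{r=0}^{r_0}2^{-r}Y_r+2^{-r_0-1}G .
$$
We have $2^{-r}Y_r\in(3/4)^rK$, and the last term lies in $B_2^n$ when $|G|\le2\sqrt n$. Therefore $\Prob(X\in5K)\ge3/4$.

Next we show that $\langle X,\xi\rangle$ has density at most $C$, for every $\xi\in S^{n-1}$. Replace $Y_{r_0},Y_{r_0-1},\dots,Y_0$, one at a time and in this order, by independent standard Gaussian vectors. When $Y_r$ is replaced, the rest of the sum $\langle X,\xi\rangle$ contains an independent Gaussian summand of standard deviation $2^{-r-1}$. The density of that summand has total variation at most $2^{r+1}$. By \eqref{vc} and integration by parts, the density of the whole sum changes at every point by at most $C4^{-r}2^{r+1}$. These errors are summable, and the final variable is Gaussian with variance at least $1$. This proves the bound.

Let $f$ be the density of the projection of $X$ onto $E$. It is even and continuous. Its integral over $5K|E$ is at least $3/4$, and its integral over any central hyperplane of $E$ is at most $C$. Theorem \ref{Kol} gives
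\begin{equation}\label{dovr}
\dovr(K|E,\mathcal I_k)\ge c\,\big|K|E\big|^{-1/k}.
\end{equation}

It remains to estimate the volume. Let $t=C_0\sqrt{8n\log(en/k)}$. The body $tK^\circ\cap E$ is the intersection of the slabs $\{x\in E:|\langle x,v\rangle|\le t\}$, where $v$ runs through the points defining $K$. We count the $\sqrt ne_j$ among the points with $r=0$. For each $r$ there are at most $2\cdot16^rn$ slabs, and the complement of each has standard Gaussian measure in $E$ at most
$$
\exp\big(-t^2/(2|v|^2)\big)\le\exp\big(-4(9/4)^r\log(en/k)\big)\le\frac kn\,e^{-4(r+1)} .
$$
These numbers are less than $1/2$, and their sum over all slabs is at most $k$. By \v Sid\'ak's inequality \cite{Si}, the Gaussian measure of $tK^\circ\cap E$ in $E$ is at least $e^{-2k}$. Hence $|K^\circ\cap E|^{1/k}\ge c/t$. The Blaschke--Santal\'o inequality now gives $|K|E|^{1/k}\le Ct/k$. Together with \eqref{dovr}, this completes the proof.
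\end{proof}

\end{document}
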